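\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}

\title{Strict monotonicity of the risk-sensitive time constant\\
and divergence of first-passage fluctuations in $\Zd$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
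We prove that the fluctuations of the first-passage time $T(0,x)$ on $\Zd$ diverge, in every direction and in every dimension $d\ge2$. Under the standard hypotheses on the edge weights, the probability that $T(0,x)$ falls in a given unit interval is at most a negative power of $\log|x|$. For a class of weights which contains all those with a density, it is at most $C\exp(-c(\log|x|)^{1/6})$. For $d\ge3$ this answers the question of whether the variance is unbounded. For $d=2$ the second estimate improves the logarithmic variance bound of Newman and Piza. We also show that the risk-sensitive time constant is strictly smaller than the usual one for every positive value of the risk parameter.
\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the size of the random fluctuations of the passage time
\begin{equation}
T(y,z)\;=\;\inf_{\pi\colon y\to z}\;\sum_{e\in\pi}\tau_e\,,\qquad y,z\in\Zd,\quad d\ge2\,.
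\end{equation}
The infimum runs over nearest-neighbor paths, and the weights $\tau_e\ge0$ are independent with common law $F$. The model goes back to Hammersley and Welsh \cite{HW}, and \cite{ADH} surveys it. Under a mild moment condition, $T(0,Nx)/N$ converges to the \emph{time constant} $\mu(x)$.

Kesten \cite{Kesten93} proved that $c\le\Var T(0,x)\le C|x|$. The upper bound was lowered to $C|x|/\log|x|$ by Benjamini, Kalai and Schramm \cite{BKS}; see \cite{DHS} for general weights. Progress on the lower bound has been confined to the plane. There, Pemantle and Peres \cite{PP} (for exponential weights) and Newman and Piza \cite{NP} showed that the variance is at least $c\log|x|$. Corresponding bounds in probability appear in \cite{PP,Chatterjee,DHHX,BC,Elboim}. Newman and Piza also obtain a power of $|x|$ in those directions in which the planar limit shape satisfies a curvature condition.

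For $d\ge3$, Kesten's constant is the best lower bound known to us. Whether the variance diverges, and whether the recentered passage times can be tight, are long-standing open problems (see \cite[Chapter~3]{ADH}). The usual planar argument perturbs the weights by a deterministic, square summable amount in such a way that every path from $0$ to $x$ is strongly affected. No such perturbation exists on a transient lattice. The results of Zhang \cite{Zhang06} and Nakajima \cite{Nak20,Nak19} do hold in all dimensions. They concern the largest deviation of the growing ball over all directions, and the difference $\E T(0,x)-\mu(x)$, and they leave open the tightness of a single passage time.

We settle both problems in Theorem~\ref{T-main}. Part of the argument resembles an idea of Arapostathis, Biswas and Saha \cite{ABS}, who view the principal eigenvalue of an elliptic operator as a risk-sensitive average. They show that it increases under every nontrivial, nonnegative local perturbation exactly when the Green's measure is infinite \cite[Lemma~2.7 and Theorem~2.3]{ABS}. The reason is that the effects of the perturbation can be summed over all the times at which it may act, and a divergent sum is incompatible with an unchanged eigenvalue. They then use strict monotonicity to determine the long-run behavior of the ground state process.

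We adopt the risk-sensitive viewpoint, though none of the theorems, of \cite{ABS}. The eigenvalue is replaced by the \emph{risk-sensitive time constant}
\begin{equation}\label{E-mu}
\mu_\theta(x)\;=\;-\lim_{N\to\infty}\frac1{\theta N}\log\E\bigl[e^{-\theta T(0,Nx)}\bigr]\,,\qquad\theta>0\,.
\end{equation}
The limit exists by the triangle inequality and Harris' inequality \cite{Harris}, and $\mu_\theta\le\mu$ by Jensen's inequality. The Green's measure is analogous to a sum over the places along a geodesic at which a rare local improvement can be inserted. This sum is large, so the cost in probability of saving one unit of time drops strictly from each scale to the next (Proposition~\ref{P-gap}). It follows that $\mu_\theta<\mu$ (Theorem~\ref{T-mono}), and that almost optimal paths cover little volume. The second fact rules out tightness (Theorem~\ref{T-general}).

A better rate comes from an analogue of the ground state, namely the conditional probability that a path is the initial piece of the geodesic, given the weights in a box. Its logarithm is $O(\log|x|)$, because the boundary of the box has polynomial size. We show that long, almost optimal detours force this logarithm to oscillate at many scales. Such detours must therefore be rare, and this leads to Theorem~\ref{T-fast}.

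Three other ideas are borrowed. Junk and Lacoin \cite{Junk,JL} gain a polynomial factor from the free location of a rare favorable region in their work on directed polymers. Section~\ref{S3} is a zero-temperature relative of the stochastic stability arguments of Aizenman and Contucci \cite{AC}. The transfer of weight between distant edges in Section~\ref{S4} is in the spirit of Mermin and Wagner \cite{MW}.

In summary, we obtain divergence of the fluctuations in all dimensions, a lower bound which exceeds every power of $\log|x|$, and strict monotonicity of $\mu_\theta$ at $\theta=0$. We do not obtain a power of $|x|$.

The hypotheses and the notation are listed in Subsections~\ref{S1.1} and~\ref{S1.2}. Section~\ref{S2} states the main theorem and proves strict monotonicity. Section~\ref{S3} deduces the divergence of fluctuations for general weights. Section~\ref{S4} contains the sharper estimate.

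\subsection{Assumptions on the model}\label{S1.1}

Let $r$ be the minimum of the support of $F$. Let $p_c\le\vec p_c$ be the critical probabilities of bond percolation and of oriented bond percolation on $\Zd$.
\begin{itemize}
\item[(A1)] \emph{Subcritical atom:} $F(\{r\})<p_c$ if $r=0$, and $F(\{r\})<\vec p_c$ if $r>0$.
\item[(A2)] \emph{Moment condition:} The minimum of $2d$ independent weights has finite mean.
\item[(A3)] \emph{Shift condition:} For some $\Delta>0$, the part of the law of $\tau_e-\Delta$ which is singular with respect to $F$ has mass less than $p_c$.
\end{itemize}
Sections~\ref{S2} and~\ref{S3} use (A1) and (A2). Section~\ref{S4} uses only (A3), which implies (A1).

Condition (A1) is the one in \cite{vdBK,NP}. It cannot be dropped: if $d=2$, $r>0$ and $F(\{r\})>\vec p_c$, then the fluctuations are bounded in a cone of directions \cite{Zhang08}. Condition (A3) holds whenever $F$ has a density, by the continuity of translations in $L^1$. It also holds for two-point laws which give mass less than $p_c$ to the smaller value.

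\subsection{Notation}\label{S1.2}

We write $|y|$ for the supremum norm and $|y|_1$ for the $\ell^1$ norm, and put $B_R=\{y\in\Zd:|y|\le R\}$ and $\partial B_R=\{y\in\Zd:|y|=R\}$. An edge lies in a set if both of its endpoints do. Paths are self-avoiding. A path $\pi$ has $|\pi|$ edges and time $\tau(\pi)=\sum_{e\in\pi}\tau_e$. We abbreviate $\E[f\one_G]$ to $\E[f;G]$, and $\avg$ denotes the arithmetic mean over a finite set. The positive constants $c$ and $C$ depend only on $d$ and $F$, and may change from line to line. Once $x$ is fixed, we set $n=|x|$ and $T=T(0,x)$.

\section{General results}\label{S2}

\subsection{Geodesics}

The first lemma collects the estimates that we take from the literature.

\begin{lemma}\label{L-known}
Under \textup{(A1)} the following hold.
\begin{itemize}
\item[(a)] The probability that some path from $0$ has at least $m$ edges and time less than $cm$ is at most $Ce^{-cm}$.
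\item[(b)] If \textup{(A2)} holds, then $\E T(0,y)\le C|y|$ and $T(0,Ny)/N\to\mu(y)$ a.s.
\item[(c)] For some $\delta_0>0$ we have $\Prob\bigl(T(0,y)\le(r+\delta_0)|y|_1\bigr)\le Ce^{-c|y|}$.
\item[(d)] There are $\delta>0$ and $b<\infty$ with the following property. Call $e$ \emph{adjustable} if $\tau_e\in(r+2\delta,b]$. Then the probability that some time-minimizing path from $0$ to $y$ has fewer than $c|y|$ adjustable edges is at most $Ce^{-c|y|}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is \cite[Proposition~5.8]{Kesten86}, part (b) is in \cite[Chapter~2]{ADH}, and part (c) is \cite[Lemma~5.5]{vdBK}, applied to truncated weights. If $F(\{r\})<p_c$, choose $\delta$ and $b$ so that an edge fails to be adjustable with probability less than $p_c$. Then (d) follows from (a), applied to the indicators of the adjustable edges. In the remaining case, (d) is Jacquet's theorem \cite{Jacquet1,Jacquet2} for the pattern formed by a single edge with weight in an interval $(r+2\delta,b]$ of positive mass.
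\end{proof}

By (a), almost surely only finitely many paths from $0$ have time below any given bound. We consider only configurations with this property. It survives a change of finitely many weights.

To break ties, enumerate the edges as $e_1,e_2,\dots$, and give $\pi$ the \emph{cost}
\[
\Bigl(\tau(\pi),\ \sum_{i\colon e_i\in\pi}2^{-i}\Bigr)\in\mathbb R^2 .
\]
Costs are additive, and we order them lexicographically. Different edge sets have different costs. \emph{The geodesic} $\gamma=\gamma(\tau)$ is the path of least cost from $0$ to $x$. Two properties are used repeatedly.
\begin{itemize}
\item[\textbf{(P1)}] A path of least cost in a family keeps this status when weights on it are lowered.
\item[\textbf{(P2)}] Every subpath of $\gamma$ is the path of least cost between its endpoints.
\end{itemize}
Lemma~\ref{L-known}(a) also gives
\begin{equation}\label{E-length}
\E\bigl[|\gamma|;T\le s\bigr]\;\le\;Ct\,\Prob(T\le s)+Ce^{-ct}\qquad\text{for }t\ge\max(s,1)\,.
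\end{equation}

\subsection{Summary of results}

Define
\[
\mathcal Q(x)\;=\;\sup_{t\in\mathbb R}\,\Prob\bigl(t\le T(0,x)\le t+1\bigr)\,,\qquad
\alpha\;=\;\frac{\log(10d+1)}{\log(10d)}-1\in(0,1)\,.
\]

\begin{theorem}\label{T-main}
Let $d\ge2$.
\begin{itemize}
\item[(a)] Under \textup{(A1)} and \textup{(A2)}, we have $\mu_\theta(x)<\mu(x)$ for all $\theta>0$ and $x\ne0$.
\item[(b)] Under \textup{(A1)} and \textup{(A2)}, we have $\mathcal Q(x)\le C(\log|x|)^{-\alpha/3}$ for $|x|\ge2$.
\item[(c)] Under \textup{(A3)}, we have $\mathcal Q(x)\le C\exp\bigl(-c(\log|x|)^{1/6}\bigr)$ for $|x|\ge2$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) is Theorem~\ref{T-mono}. Parts (b) and (c) follow from Theorems~\ref{T-general} and~\ref{T-fast}, by covering a unit interval with boundedly many intervals of length $\delta$ or $\Delta$.
\end{proof}

\begin{corollary}
In case \textup{(b)} we have $\Var T(0,x)\ge c(\log|x|)^{2\alpha/3}$ for large $|x|$, and in case \textup{(c)} we have $\Var T(0,x)\ge\exp\bigl(c(\log|x|)^{1/6}\bigr)$ for large $|x|$. In both cases, if $|x_k|\to\infty$ and $t_k\in\mathbb R$, then $|T(0,x_k)-t_k|\to\infty$ in probability.
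\end{corollary}

\begin{proof}
For all $t\in\mathbb R$ and $m\in\mathbb N$ we have $\Prob(|T(0,x)-t|\le m)\le2m\mathcal Q(x)$. This gives the last claim. For the variance, take $m=\lfloor1/(4\mathcal Q(x))\rfloor$.
\end{proof}

\subsection{Strict monotonicity}

\begin{definition}
An \emph{$\ell$-link} is a pair $\kappa=(z,w)$ with $|w-z|=\ell$. Its \emph{box} is $z+B_\ell$. Let $\sigma_\kappa$ be the path of least cost from $z$ to $w$ within the box, let $T_\kappa=\tau(\sigma_\kappa)$, and let
\[
s_\kappa\;=\;\min\bigl\{s:\Prob(T_\kappa\le s)\ge\ell^{-3d}\bigr\}\,.
\]
The link is \emph{ordinary} if $T_\kappa\ge s_\kappa$. A path \emph{traverses} $\kappa$ if it has a subpath from $z$ to $w$ within the box.
\end{definition}

A link fails to be ordinary with probability at most $\ell^{-3d}$. If $\gamma$ traverses $\kappa$, then by (P2) the subpath in question is $\sigma_\kappa$.

\begin{lemma}\label{L-ordinary}
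Let $\ell$ be larger than a constant depending on $d$, and let $R\ge12\ell$. With probability at least $1-e^{-R/4\ell}$, every path from $0$ to $\partial B_R$ traverses at least $R/8\ell$ ordinary $\ell$-links whose boxes lie in $B_R$.
\end{lemma}

\begin{proof}
Stop the path at its first visit to $\partial B_R$, and let $m=\lfloor R/3\ell\rfloor\ge R/4\ell$. Put $z_0=0$, and for $i<m-1$ let $z_{i+1}$ be the last vertex of the path at distance $3\ell$ from $z_i$. Inductively $|z_i|\le3\ell i\le R-3\ell$. Hence $z_{i+1}$ exists, and after it the path stays at distance at least $3\ell$ from $z_i$. The boxes $z_i+B_\ell$, $i<m$, are therefore disjoint subsets of $B_R$, and the path traverses a link starting at each $z_i$.

There are at most $(C\ell^{d-1})^m$ possible sequences $(z_i)$. A given vertex starts a link which is not ordinary with probability at most $C\ell^{-2d-1}$. By independence, the probability that this happens at half or more of the points of some sequence is at most
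\[
(C\ell^{d-1})^m\,2^m\,(C\ell^{-2d-1})^{m/2}\;\le\;(C\ell^{-3/2})^m\;\le\;e^{-m}.\qedhere
\]
\end{proof}

The next estimate plays the part of the divergent Green's measure.

\begin{lemma}\label{L-green}
Let $\ell$ be as in Lemma~\ref{L-ordinary}, and let $L\ge12\ell$. Let $\bar\kappa=(0,y)$ be an $L$-link, and put $p(s)=\Prob(T_{\bar\kappa}\le s)$. Suppose that $u>0$ and that $A_\kappa=\{T_\kappa\le s_\kappa-u\}$ has positive probability for every $\ell$-link $\kappa$. Let $Y=\sum_\kappa\one_{A_\kappa}/\Prob(A_\kappa)$, the sum being over the $\ell$-links with box in $B_L$. Then
\begin{equation}\label{E-green}
\frac L{8\ell}\bigl(p(s)-e^{-L/4\ell}\bigr)\;\le\;\E\bigl[Y;\,T_{\bar\kappa}\le s-u\bigr]\qquad\forall\,s\in\mathbb R\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $T'$ denote passage times within $B_L$. For $\kappa=(z,w)$, put $E_\kappa=\{T'(0,z)+s_\kappa+T'(w,y)\le s\}$. If $T_{\bar\kappa}\le s$, then $E_\kappa$ occurs for every ordinary link traversed by $\sigma_{\bar\kappa}$. By Lemma~\ref{L-ordinary}, the left side of \eqref{E-green} is thus at most $\sum_\kappa\Prob(E_\kappa)$.

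The events $E_\kappa$ and $A_\kappa$ are decreasing, and together they imply $T_{\bar\kappa}\le s-u$. Harris' inequality gives $\Prob(E_\kappa)\Prob(A_\kappa)\le\Prob(A_\kappa,\,T_{\bar\kappa}\le s-u)$. Divide by $\Prob(A_\kappa)$ and sum.
\end{proof}

\begin{proposition}\label{P-gap}
There are $\ell_0\ge2$ and $u_0>0$ such that, with $\ell_{j+1}=\ell_j^{10d}$ and $u_{j+1}=(10d+1)u_j$, every pair $(\ell,u)=(\ell_j,u_j)$ satisfies
\begin{equation}\label{E-gap}
\Prob(T_\kappa\le s_\kappa-u)\;\ge\;\ell^{-20d^2}\qquad\text{for all $\ell$-links }\kappa\,.
\end{equation}
In particular, $u_j$ is a constant multiple of $(\log\ell_j)^{1+\alpha}$.
\end{proposition}

\begin{proof}
Fix a large $\ell$. By Lemma~\ref{L-known}(c), every $\ell$-link has $s_\kappa>r|w-z|_1+\delta_0$. Its box contains a path from $z$ to $w$ with $|w-z|_1$ edges, so $\Prob(A_\kappa)>0$ for $u=u_0:=\delta_0/2$. Since $\ell$ is fixed, $Y\le CL^d$. Take $s=s_{\bar\kappa}$ in \eqref{E-green}. We get $p(s_{\bar\kappa}-u_0)\ge cL^{1-4d}$ for all large $L$. Hence \eqref{E-gap} holds for $(\ell_0,u_0)$ whenever $\ell_0$ is large enough.

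Now assume \eqref{E-gap} for a pair $(\ell,u)$ with $\ell$ large, and let $L=\ell^{10d}$. Then $\Prob(A_\kappa)\ge L^{-2d}$. So $L^{-2d}Y$ is a sum of at most $L^{2d}$ variables with values in $[0,1]$, and its mean is at most $1$. Sort the links by $w-z$ and by the residue of $z$ modulo $2\ell+1$. This splits the sum into at most $C\ell^{2d-1}$ sums $Y'$ of independent variables, and each satisfies $\E e^{Y'}\le e^{(e-1)\E Y'}\le e^2$. Therefore $L^{-2d}Y\le C\ell^{2d}$ outside an event of probability $C\ell^{2d}e^{-\ell}$, and \eqref{E-green} yields
\[
\frac L{8\ell}\bigl(p(s)-e^{-L/4\ell}\bigr)\;\le\;CL^{2d}\ell^{2d}\,p(s-u)+CL^{5d}e^{-\ell}.
\]
Both exponential terms are smaller than any fixed negative power of $L$ when $\ell$ is large, and $\ell^{2d+1}\le L^{1/4}$. Consequently,
\[
p(s-u)\;\ge\;L^{1/2-2d}\,p(s)\qquad\text{whenever }p(s)\ge L^{-20d^2}.
\]
Apply this $10d+1$ times, starting from $p(s_{\bar\kappa})\ge L^{-3d}$. Each application is legitimate, because
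\[
3d+(10d+1)\bigl(2d-\tfrac12\bigr)\;=\;20d^2-\tfrac12\,.
\]
The result is \eqref{E-gap} for the pair $(L,(10d+1)u)$.
\end{proof}

We next bound the number of links that lie on almost optimal paths. Put $\beta=20d^2+2d$, and for $\kappa=(z,w)$ put $\widehat T_\kappa=T(0,z)+s_\kappa+T(w,x)$.

\begin{lemma}\label{L-volume}
If $(\ell,u)$ satisfies \eqref{E-gap}, then for all $x$ and $t$,
\[
\sum_\kappa\Prob\bigl(\widehat T_\kappa<T+u,\ \widehat T_\kappa\le t+u\bigr)\;\le\;C\ell^\beta\,\E\bigl[|\gamma|;T\le t\bigr]\,,
\]
where the sum is over all $\ell$-links.
\end{lemma}

\begin{proof}
Let $T^\kappa\in[T,\infty]$ be the passage time from $0$ to $x$ along paths that use no edge of the box of $\kappa$. The event in the statement is contained in
\[
E_\kappa=\{\widehat T_\kappa<T^\kappa+u,\ \widehat T_\kappa\le t+u\}\,,
\]
which is decreasing in the weights inside the box. Harris' inequality, applied conditionally on the other weights, gives $\Prob(E_\kappa)\le\ell^{20d^2}\Prob(E_\kappa\cap A_\kappa)$. On $E_\kappa\cap A_\kappa$ we have $T\le\widehat T_\kappa-u$. Hence $T\le t$ and $T<T^\kappa$, so that $\gamma$ uses an edge of the box. Finally, each edge lies in the boxes of at most $C\ell^{2d}$ links.
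\end{proof}

\begin{theorem}\label{T-mono}
Under \textup{(A1)} and \textup{(A2)}, we have $\mu_\theta(x)<\mu(x)$ for all $\theta>0$ and $x\ne0$.
\end{theorem}

\begin{proof}
Fix $(\ell,u)=(\ell_j,u_j)$ with $j$ large. We use the preceding lemmas with endpoint $Nx$, so that $n=N|x|$. Let $p(s)=\Prob(T\le s)$, and let $s_N$ be a median of $T$. By Lemma~\ref{L-known}(b), $s_N\le Cn$ and $s_N/N\to\mu(x)$.

Every ordinary link traversed by $\gamma$ has $\widehat T_\kappa\le T$. Lemma~\ref{L-ordinary}, Lemma~\ref{L-volume} with $t=s-u$, and \eqref{E-length} therefore give
\[
\frac n{8\ell}\bigl(p(s)-e^{-n/4\ell}\bigr)\;\le\;C\ell^\beta\bigl(n\,p(s-u)+e^{-cn}\bigr)\qquad\text{for }s\le s_N\,.
\]
For large $N$ it follows that $p(s-u)\ge\ell^{-\beta-2}p(s)$ whenever $s\le s_N$ and $p(s)\ge e^{-n/8\ell}$. Starting at $s_N$, we may apply this $k=\lfloor n/\ell^2\rfloor$ times. Thus $p(s_N-ku)\ge\frac12\ell^{-(\beta+2)k}$, and by \eqref{E-mu},
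\[
\mu_\theta(x)\;\le\;\mu(x)-\frac{|x|}{\ell^2}\Bigl(u-\frac{\beta+2}\theta\log\ell\Bigr)\,.
\]
The last factor is positive for large $j$, since $u_j/\log\ell_j\to\infty$.
\end{proof}

\section{Divergence of fluctuations for general weights}\label{S3}

In this section we lower, one at a time, the adjustable edges of a link on the geodesic. If $T$ were concentrated, each step would multiply by a definite factor the number of links that the geodesic can be made to use. Lemma~\ref{L-volume} does not allow such growth.

\begin{theorem}\label{T-general}
Under \textup{(A1)} and \textup{(A2)}, we have $\Prob(t-\delta<T\le t)\le C(\log n)^{-\alpha/3}$ for all $t\in\mathbb R$ and $n=|x|\ge2$.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Let $(\ell,u)$ be the last pair in Proposition~\ref{P-gap} with $\log\ell\le(\log n)^{1/3}$, so that $\log\ell\ge(\log n)^{1/3}/(10d)$. Let $K=\lfloor u/2b\rfloor$, which is of order $(\log\ell)^{1+\alpha}$.

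\smallskip\noindent\emph{Step 1. Weighted counts of links.}
Call an $\ell$-link $\kappa$ \emph{admissible} if it is ordinary and $\sigma_\kappa$ has at least $K$ adjustable edges. Let $\xi_1,\dots,\xi_K$ be independent of each other and of $\tau$, with law $F$ conditioned on $[r,r+\delta]$. For admissible $\kappa$ and $0\le k\le K$, let $\tau^{\kappa,k}$ be the configuration in which the first $k$ adjustable edges of $\sigma_\kappa$ are given the weights $\xi_1,\dots,\xi_k$. By (P1), this does not change $\sigma_\kappa$.

For each choice of $k$ edges in the box, the replacement has density at most $F([r,r+\delta])^{-k}$. There are at most $(C\ell^d)^k$ choices. Hence there is a function $\phi_{\kappa,k}$ of the weights in the box, with $0\le\phi_{\kappa,k}\le\ell^{2dK}$, such that
\[
\E\bigl[f(\tau^{\kappa,k});\,\kappa\text{ admissible}\bigr]\;=\;\E[f\phi_{\kappa,k}]\qquad\forall\,f\ge0\,.
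\]
Define
\[
S_k\;=\;\sum_\kappa\phi_{\kappa,k}\one\{\gamma\text{ traverses }\kappa\}\,,\qquad\Sigma_i\;=\;S_0+\dots+S_i\,.
\]
Let $E_{\kappa,k}$ be the event that $\kappa$ is admissible for $\tau$ and is traversed by $\gamma(\tau^{\kappa,k})$. Then
\begin{equation}\label{E-Sk}
\E[S_kf]\;=\;\sum_\kappa\E\bigl[f(\tau^{\kappa,k});E_{\kappa,k}\bigr]\,.
\end{equation}

\smallskip\noindent\emph{Step 2. Bounds on the counts.}
The variable $S_0$ is the number of admissible links traversed by $\gamma$. Let $G=\{S_0\ge n/8\ell,\ T\le n\ell\}$. By Lemma~\ref{L-ordinary}, (P2), and Lemma~\ref{L-known}(b) and (d),
\[
\Prob(G^c)\;\le\;e^{-n/4\ell}+Cn^d\ell^de^{-c\ell}+C/\ell\;\le\;C/\ell\,.
\]
On $E_{\kappa,k}$, the path $\gamma(\tau^{\kappa,k})$ has $\tau$-time at most $T(\tau^{\kappa,k})+Kb$, and it traverses a link which is ordinary for $\tau$. Thus $\widehat T_\kappa(\tau)\le T(\tau^{\kappa,k})+u/2$. Also $T(\tau^{\kappa,k})\le T(\tau)$. By \eqref{E-Sk}, Lemma~\ref{L-volume} and \eqref{E-length},
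\begin{equation}\label{E-Supper}
\E[\Sigma_K;\,T\le n\ell]\;\le\;C(K+1)\,\ell^{\beta+1}n\,.
\end{equation}

\smallskip\noindent\emph{Step 3. Lowering one more edge.}
Let $k<K$. On $E_{\kappa,k}$, passing from $\tau^{\kappa,k}$ to $\tau^{\kappa,k+1}$ lowers one edge of the current geodesic by at least $\delta$. So the geodesic is unchanged, $E_{\kappa,k+1}$ occurs, and $T$ drops by at least $\delta$. In each $\Sigma_i$, only the links whose boxes contain that edge are affected. Hence $\Sigma_i$ changes by at most $D:=\ell^{3dK}$. Note that $\log D\le C(\log n)^{(2+\alpha)/3}=o(\log n)$.

For $k\le i<K$ we conclude from \eqref{E-Sk} that
\[
\E\Bigl[\frac{S_{k+1}}{\Sigma_{i+1}+D};\,T\le t-\delta\Bigr]\;\ge\;\E\Bigl[\frac{S_k}{\Sigma_{i+1}+2D};\,T\le t\Bigr]\,.
\]
The sum of the left sides over $0\le k\le i$ is at most $\Prob(T\le t-\delta)$. Using $1-1/y\le\log y$, we get
\[
\Prob(t-\delta<T\le t)\;\le\;\E\Bigl[1-\frac{\Sigma_i}{\Sigma_{i+1}+2D}\Bigr]
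\;\le\;\Prob(G^c)+\frac{16D\ell}n+\E\Bigl[\log\frac{\Sigma_{i+1}}{\Sigma_i};G\Bigr]\,.
\]
Now average over $0\le i<K$. The logarithms telescope, and Jensen's inequality and \eqref{E-Supper} give
\[
\E\Bigl[\log\frac{\Sigma_K}{\Sigma_0};G\Bigr]\;\le\;\log\Bigl(1+\frac{8\ell}n\,\E[\Sigma_K;G]\Bigr)\;\le\;C\log\ell\,.
\]
Therefore
\[
\Prob(t-\delta<T\le t)\;\le\;\frac C\ell+\frac{16D\ell}n+\frac{C\log\ell}K\;\le\;C(\log n)^{-\alpha/3}.\qedhere
\]
\end{proof}

\section{The ground state and a sharper estimate}\label{S4}

From here on we assume (A3). Of the preceding material we need only Lemma~\ref{L-known}(a), (P1) and (P2). Our goal is the following.

\begin{theorem}\label{T-fast}
Under \textup{(A3)}, we have $\Prob(t<T\le t+\Delta)\le C\exp\bigl(-c(\log n)^{1/6}\bigr)$ for all $t\in\mathbb R$ and $n=|x|\ge2$.
\end{theorem}

\subsection{Marked edges and detours}

Discard the singular part of the law of $\tau_e-\Delta$, together with the set on which the density of the other part exceeds a large constant. By (A3), this produces an indicator function $a$ and a bounded function $g\ge0$ such that $\Prob(a(\tau_e)=0)<p_c$ and
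\begin{equation}\label{E-shift}
\E\bigl[a(\tau_e)f(\tau_e-\Delta)\bigr]\;=\;\E\bigl[g(\tau_e)f(\tau_e)\bigr]\qquad\forall\,f\ge0\,.
\end{equation}
We write $a_e=a(\tau_e)$ and $g_e=g(\tau_e)$. We let $\tau\pm\Delta_e$ be the configuration in which $\tau_e$ is replaced by $\tau_e\pm\Delta$.

Let $n$ be large, let $\ell=\lceil\log^2n\rceil$, and let $M=4^m$ be the largest power of $4$ with $4\ell M\le n$. The integers $s\in\{1,\dots,M\}$ are called \emph{blocks}. Let $\gamma_s$ be the part of $\gamma$ up to its first visit to $\partial B_{4\ell s}$. The \emph{marked edges} of block $s$ are the $\ell$ edges of $\gamma$ that follow its first visit to $\partial B_{4\ell s-2\ell}$. They belong to $\gamma_s$, and they lie in $B_{4\ell s}$ but not in $B_{4\ell(s-1)}$.

For a set $W$ of blocks, $\langle\,\cdot\,\rangle_W$ denotes the average over their marked edges. We omit $W$ when it consists of all the blocks. By Lemma~\ref{L-known}(a) for the weights $a_e$, and a union bound over starting points in $B_n$, there is $c_0>0$ such that
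\begin{equation}\label{E-good}
\Prob\bigl(\langle a_e\rangle_{\{s\}}\ge c_0\text{ for all }s\bigr)\;\ge\;1-C/n\,.
\end{equation}

A \emph{detour} is a path that joins two distinct vertices of $\gamma$ and uses no edge of $\gamma$. It \emph{spans} the edges of $\gamma$ between those vertices. A path from $0$ to $x$ is the geodesic if and only if each of its detours costs more than the piece it spans. Necessity is (P2). For sufficiency, split a competitor into detours and edges of the given path. These edges and the spanned pieces cover that path.

\begin{definition}
A detour is \emph{tight} if its cost is less than the cost of the piece it spans plus $(\Delta,0)$. Its \emph{range} is the interval of blocks in which it spans at least one marked edge, and its \emph{length} is the number of these blocks. For a marked edge $e$, let $\zeta_e$ be the least length of a tight detour spanning $e$, with $\zeta_e=\infty$ if there is none. We write $e\prec e'$ if every tight detour that spans $e$ also spans $e'$.
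\end{definition}

For distinct marked edges $e$ and $e'$ (with $\tau_{e'}\ge\Delta$), the criterion above shows that
\begin{equation}\label{E-feasible}
\gamma(\tau+\Delta_e)=\gamma\iff\zeta_e=\infty\,,\qquad\quad
\gamma(\tau+\Delta_e-\Delta_{e'})=\gamma\iff e\prec e'\,.
\end{equation}
For bounded $f$ we also have
\begin{equation}\label{E-lower}
\E\bigl\langle a_e\,f(\tau-\Delta_e)\bigr\rangle_W\;=\;\E\bigl[f\,\langle g_e\one\{\zeta_e=\infty\}\rangle_W\bigr]\,.
\end{equation}
To see this, split the left side according to the value $\pi$ of $\gamma$, which fixes the marked edges, and apply \eqref{E-shift} to the coordinate $e$. The event $\{\gamma=\pi\}$ turns into $\{\gamma(\tau+\Delta_e)=\pi\}$. By (P1) and \eqref{E-feasible}, the latter equals $\{\gamma=\pi,\ \zeta_e=\infty\}$.

The quantity to be estimated is the bounded, nonincreasing function
\[
\Theta(\rho)\;=\;\E\bigl\langle g_e\one\{\rho<\zeta_e<\infty\}\bigr\rangle\,,\qquad\rho\in\{1,\dots,M\}\,.
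\]

Let $\osc f$ be the supremum of $|f(\tau)-f(\tau')|$ over pairs of configurations that have the same geodesic and differ only at one or two of its marked edges. A change of this kind can affect the event $\{\zeta_e>\rho\}$ only if $e$ is within $\rho$ blocks of a changed edge. Hence
\begin{equation}\label{E-osc}
\osc\,\langle g_e\one\{\zeta_e>\rho\}\rangle_W+\osc\,\langle a_e\rangle_W\;\le\;C\rho/|W|\,.
\end{equation}

\begin{lemma}\label{L-slow}
Let $\Phi$ and $\widehat\Phi$ be bounded functions of $\tau$. Suppose that $|\E[f\Phi]|\le C\osc f$ for all bounded $f$, and that $\osc\widehat\Phi\le\eta^2$ for some $\eta>0$. Then $\E|\Phi|\le2\,\E|\Phi-\widehat\Phi|+C\eta$.
\end{lemma}

\begin{proof}
Let $f$ be $\widehat\Phi/\eta$ truncated to $[-1,1]$. Then $\osc f\le\eta$ and $|\widehat\Phi|\le\eta+f\widehat\Phi$. Hence $\E|\widehat\Phi|\le C\eta+\E|\Phi-\widehat\Phi|$.
\end{proof}

\begin{lemma}\label{L-reduce}
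For all $t$ and $\rho$ we have $\Prob(t<T\le t+\Delta)\le C\bigl(\Theta(\rho)+\sqrt{\rho/M}\,\bigr)$.
\end{lemma}

\begin{proof}
Let $\Phi=\langle g_e\one\{\zeta_e=\infty\}-a_e\rangle$ and $\widehat\Phi=\langle g_e\one\{\zeta_e>\rho\}-a_e\rangle$. By \eqref{E-lower},
\[
\E[f\Phi]=\E\bigl\langle a_e\bigl(f(\tau-\Delta_e)-f(\tau)\bigr)\bigr\rangle\,.
\]
Lemma~\ref{L-slow} and \eqref{E-osc} give $\E|\Phi|\le2\Theta(\rho)+C\sqrt{\rho/M}$. For $f=\one\{T\le t\}$, the right side of the display equals $\E[\langle a_e\rangle;\,t<T\le t+\Delta]$. Now use \eqref{E-good}.
\end{proof}

Long tight detours have few endpoints, in the following sense.

\begin{lemma}\label{L-ends}
Let $\cD_s(\rho)$ be the event that $s$ is an endpoint of the range of a tight detour of length greater than $\rho$. Then $\sum_s\Prob(\cD_s(\rho))\le CM/\rho$.
\end{lemma}

\begin{proof}
We treat right endpoints; left endpoints are handled symmetrically. For $s\ge2$, let $D_s$ be the event that $s-1$ is the right endpoint of such a range. The detour in question spans no marked edge of block $s$, so it stays tight when one of these edges is lowered. By \eqref{E-good} and \eqref{E-lower},
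\[
c_0\Prob(D_s)-C/n\;\le\;\E\bigl[\langle a_e\rangle_{\{s\}};D_s\bigr]
\;\le\;\E\bigl[\langle g_e\one\{\zeta_e=\infty\}\rangle_{\{s\}};D_s\bigr]\;\le\;C\,\Prob(D_s')\,.
\]
Here $D_s'$ is the event that $D_s$ occurs and that block $s$ has a marked edge with $\zeta_e=\infty$. On $D_s$, all marked edges of the blocks $s-\rho,\dots,s-2$ are spanned by a tight detour. So $D'_s$ and $D'_{s'}$ are disjoint when $2\le s-s'\le\rho$, and $\sum_s\Prob(D_s')\le CM/\rho$. The right endpoint $M$ contributes at most $1$.
\end{proof}

\subsection{The ground state}

For a path $\pi$, let $\Psi_s(\pi;\tau)$ be the probability that $\gamma_s=\pi$ when the weights in $B_{4\ell s}$ are those of $\tau$ and all other weights are sampled afresh. Put
\[
\psi_s\;=\;\log\Psi_s(\gamma_s;\tau)\,.
\]
Let $\cF_s$ be the $\sigma$-field generated by $\gamma_s$ and the weights in $B_{4\ell s}$. These $\sigma$-fields increase with $s$. We label marked edges by their block and their position in it. Those of the blocks $1,\dots,s$ are then $\cF_s$-measurable.

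\begin{lemma}\label{L-psi}
The following hold.
\begin{itemize}
\item[(a)] With probability at least $1-C/n$, we have $-2d\log n\le\psi_s\le0$ for all $s$.
\item[(b)] Let $e$ be a marked edge of one of the blocks $1,\dots,s$, and let $q_s(e)=\Prob(\zeta_e<\infty\mid\cF_s)$. Then, almost surely,
\[
\Psi_s(\gamma_s;\tau+\Delta_e)\;=\;\bigl(1-q_s(e)\bigr)\,\Psi_s(\gamma_s;\tau)\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By (P2), $\gamma_s$ is determined by its endpoint and the weights in $B_{4\ell s}$. Given these weights, it therefore takes at most $Cn^{d-1}$ values. So $\Prob(\psi_s<-2d\log n)\le Cn^{-d-1}$, and (a) follows. For (b), if $e\in\pi$, then (P1) and \eqref{E-feasible} give $\{\gamma_s(\tau+\Delta_e)=\pi\}=\{\gamma_s=\pi,\ \zeta_e=\infty\}$. Integrate over the weights outside $B_{4\ell s}$.
\end{proof}

For $0\le i<m$, partition the blocks into consecutive intervals of $4^{i+1}$ blocks. These are the intervals of \emph{level} $i$. The quarters of such an interval $I$ are $I_1,I_2,I_3,I_4$, from left to right. With $H=(\log n)^{2/3}$, define
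\begin{gather*}
Q_I\;=\;\avg_{s\in I_3}\psi_s-\avg_{s\in I_1}\psi_s\,,\qquad
z_{I,s}\;=\;\Prob\bigl(|Q_I|>H\bigm|\cF_s\bigr)\,,\\
w_I\;=\;\one\{|Q_I|\le H\}\,\avg_{s\in I_3}\one\{z_{I,s}\le\tfrac14\}\,.
\end{gather*}
The bound on $\psi$ prevents $Q_I$ from being large at many levels.

\begin{lemma}\label{L-haar}
There is a constant $C_1$ with the following property. Let $1\le j\le m$, and fix $N\ge C_1jH$ distinct levels. Let $v$ be a uniformly chosen block, independent of $\tau$. Let $\mathcal I(v)$ be the set of intervals $I$ of those levels for which $v\in I_2$. Then
\[
\Prob\Bigl(\sum_{I\in\mathcal I(v)}w_I<\frac N{16}\Bigr)\;\le\;C\,4^{-j}.
\]
\end{lemma}

\begin{proof}
Put
\[
X=\sum_{I\in\mathcal I(v)}\one\{|Q_I|>H\}\,,\qquad Z=\sum_{I\in\mathcal I(v)}\ \avg_{s\in I_3}z_{I,s}\,.
\]
Then $\sum w_I\ge|\mathcal I(v)|-X-4Z$. We estimate the three terms.

The variable $|\mathcal I(v)|$ is binomial with parameters $N$ and $\frac14$. So it is at least $N/8$, except with probability $e^{-N/32}$.

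Next, fix $\tau$ in the event of Lemma~\ref{L-psi}(a), and let $\Lambda=2d\log n$. The averages of $\psi$ over the intervals containing $v$, taken from the largest interval down to the single block, form a martingale with values in $[-\Lambda,0]$. Its step from $I$ to a quarter of $I$ has conditional variance at least $Q_I^2/8$. Hence at every stage, the sum of $Q_I^2$ over the remaining intervals containing $v$ has conditional mean at most $8\Lambda^2$. It exceeds $16\Lambda^2$ with conditional probability at most $\frac12$, and each of its terms is at most $\Lambda^2$. Restarting each time that $16\Lambda^2$ is exceeded, we find that the whole sum is at most $34j\Lambda^2$, except with probability $4^{-j}$. In that case $X\le34j\Lambda^2/H^2\le CjH$.

Finally, fix $v$ and choose $s_I\in I_3$ for each $I\in\mathcal I(v)$. If $I\subsetneq I'$ both belong to $\mathcal I(v)$, then $I\subset I_2'$, so that $Q_I$ is $\cF_{s_{I'}}$-measurable. Every event $E$ satisfies $\E[e^{-\one_E}\mid\cF_s]\le\exp(-\frac12\Prob(E\mid\cF_s))$. Successive conditioning gives
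\[
\E\exp\Bigl(\tfrac12\sum_{I\in\mathcal I(v)}z_{I,s_I}-X\Bigr)\;\le\;1\,.
\]
Averaging over the choices $(s_I)$ and using Jensen's inequality, we obtain $\E e^{Z/2-X}\le1$. Thus $Z\le2X+2j\log4$, except with probability $4^{-j}$.

Altogether, $\sum w_I\ge N/8-CjH$ outside an event of probability $e^{-N/32}+C/n+2\cdot4^{-j}$. The lemma follows if $C_1$ is large.
\end{proof}

\subsection{Transfer of weight and proof of Theorem~\ref{T-fast}}

We now move an amount $\Delta$ of weight from a marked edge of $I_2$ to a marked edge of $I_4$. Detours that span both edges do not feel this transfer. As a result, it almost preserves the law of $\tau$, unless tight detours of intermediate length are common. On the other hand, the transfer increases $Q_I$ by Lemma~\ref{L-psi}(b). Comparing the two effects gives the main estimate.

\begin{lemma}\label{L-scale}
For $1\le j\le i\le m-j$, and with the average taken over the intervals of level $i$,
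\[
\avg_I\ \E\bigl[w_I\,\langle g_e\one\{4^{i+j}<\zeta_e<\infty\}\rangle_{I_2}\bigr]
\;\le\;CH\bigl(\Theta(4^{i-j})-\Theta(4^{i+j})+2^{-j}\bigr)\,.
\]
\end{lemma}

\begin{proof}
Put $\rho=4^{i-j}$, $\rho'=4^{i+j}$ and $\cD_I=\bigcup_{s\in I}\cD_s(\rho')$. By Lemma~\ref{L-ends},
\begin{equation}\label{E-DI}
\avg_I\Prob(\cD_I)\;\le\;C4^{-j}.
\end{equation}
Outside $\cD_I$, a tight detour of length greater than $\rho'$ spans either all or none of the marked edges of $I$. So for marked edges $e,e'$ of $I$,
\begin{equation}\label{E-all}
\zeta_e>\rho'\ \Longrightarrow\ e\prec e'\qquad\text{on }\cD_I^c\,.
\end{equation}

\smallskip\noindent\emph{Step 1. The transfer is almost balanced.}
Let $\langle\!\langle\,\cdot\,\rangle\!\rangle$ be the average over pairs of marked edges $e$ of $I_2$ and $e'$ of $I_4$. Define
\[
\Phi_I\;=\;\bigl\langle\!\bigl\langle\,g_ea_{e'}\one\{e\prec e'\}-a_eg_{e'}\one\{e'\prec e\}\,\bigr\rangle\!\bigr\rangle\,.
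\]
In the second term of $\E[f\Phi_I]$, split according to the value $\pi$ of $\gamma$. By \eqref{E-feasible}, the resulting event is $\{\gamma(\tau)=\gamma(\tau-\Delta_e+\Delta_{e'})=\pi\}$. Applying \eqref{E-shift} to both coordinates $e$ and $e'$, we obtain
\begin{equation}\label{E-transfer}
\E[f\Phi_I]\;=\;\E\bigl\langle\!\bigl\langle\,g_ea_{e'}\one\{e\prec e'\}\bigl(f(\tau)-f(\tau+\Delta_e-\Delta_{e'})\bigr)\bigr\rangle\!\bigr\rangle\,.
\end{equation}
In particular, $|\E[f\Phi_I]|\le C\osc f$.

Let $\widehat\Phi_I$ be defined like $\Phi_I$, with $\{e\prec e'\}$ replaced by $\{\zeta_e>\rho\}$ and $\{e'\prec e\}$ replaced by $\{\zeta_{e'}>\rho\}$. It is a difference of products of the averages in \eqref{E-osc}, so $\osc\widehat\Phi_I\le C4^{-j}$. A detour that spans both $e$ and $e'$ has length greater than $|I_3|\ge\rho$. Hence $e\prec e'$ implies $\zeta_e>\rho$, and likewise with the edges exchanged. Together with \eqref{E-all}, this shows that
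\[
|\Phi_I-\widehat\Phi_I|\;\le\;C\,\langle g_e\one\{\rho<\zeta_e\le\rho'\}\rangle_I+C\one_{\cD_I}\,.
\]
By Lemma~\ref{L-slow} and \eqref{E-DI},
\begin{equation}\label{E-balance}
\avg_I\E|\Phi_I|\;\le\;C\bigl(\Theta(\rho)-\Theta(\rho')+2^{-j}\bigr)\,.
\end{equation}

\smallskip\noindent\emph{Step 2. The transfer moves $Q_I$.}
Suppose that $e\prec e'$, so that $\tau$ and $\tau'=\tau+\Delta_e-\Delta_{e'}$ have the same geodesic. For $s\in I_1$ the box $B_{4\ell s}$ contains neither edge. For $s\in I_3$ it contains $e$ but not $e'$. Lemma~\ref{L-psi}(b) gives
\[
Q_I(\tau)-Q_I(\tau')\;=\;-\avg_{s\in I_3}\log\bigl(1-q_s(e)\bigr)\;\ge\;\avg_{s\in I_3}q_s(e)\,.
\]
In \eqref{E-transfer}, let $f$ be $Q_I$ truncated to $[-H-1,H+1]$. Then $f(\tau)-f(\tau')$ is nonnegative, and it is at least $\avg_{s\in I_3}q_s(e)$ when $|Q_I(\tau)|\le H$. Let
\[
Y_e\;=\;\bigl\{|Q_I|\le H,\ \text{and $e\prec e'$ for all marked edges $e'$ of $I_4$}\bigr\}\,.
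\]
Using \eqref{E-good}, we obtain
\begin{equation}\label{E-push}
(H+1)\,\E|\Phi_I|\;\ge\;c_0\,\avg_{s\in I_3}\E\bigl\langle g_e\,q_s(e)\one_{Y_e}\bigr\rangle_{I_2}-C/n\,.
\end{equation}

We claim that on $\{z_{I,s}\le\frac14\}$,
\[
q_s(e)\,\Prob(Y_e\mid\cF_s)\;\ge\;\tfrac14\,\Prob(Y_e,\ \zeta_e<\infty\mid\cF_s)\,.
\]
This is clear if $q_s(e)\ge\frac12$. Otherwise $\Prob(Y_e\mid\cF_s)\ge\frac14$, because $Y_e\supset\{\zeta_e=\infty,\ |Q_I|\le H\}$. The left side is then at least $q_s(e)/4$, which proves the claim.

The variables $g_e$, $q_s(e)$ and $z_{I,s}$ are $\cF_s$-measurable. The claim and \eqref{E-all} therefore yield
\[
\E\bigl[g_e\,q_s(e);Y_e\bigr]\;\ge\;\tfrac14\,\E\bigl[g_e;\ z_{I,s}\le\tfrac14,\ |Q_I|\le H,\ \rho'<\zeta_e<\infty\bigr]-C\,\Prob(\cD_I)\,.
\]
Insert this in \eqref{E-push}, average over $I$, and apply \eqref{E-DI} and \eqref{E-balance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-fast}]
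Let $j\ge1$, $k\ge0$ and $N\ge C_1jH$ be integers with $k+N+2j\le m$, and put $\rho_*=4^{k+N+2j}$. Sum the inequality of Lemma~\ref{L-scale} over the $N$ levels $k+j\le i<k+j+N$. The right sides telescope, and their sum is at most $CH\bigl(j\,\Theta(4^k)+N2^{-j}\bigr)$.

On the left we use $4^{i+j}\le\rho_*$. The second quarters of each level cover one fourth of the blocks. So, with $v$ as in Lemma~\ref{L-haar}, the sum of the left sides is at least
\[
4\,\E\Bigl[\langle g_e\one\{\rho_*<\zeta_e<\infty\}\rangle_{\{v\}}\sum_{I\in\mathcal I(v)}w_I\Bigr]
\;\ge\;\frac N4\bigl(\Theta(\rho_*)-C4^{-j}\bigr)\,.
\]
Hence
\[
\Theta(4^{k+N+2j})\;\le\;\frac{CjH}N\,\Theta(4^k)+CH2^{-j}.
\]

Take $N=\lceil C_2jH\rceil$, with $C_2\ge C_1$ so large that the first coefficient is at most $\frac12$. Then take $j=\lfloor c_1(\log n)^{1/6}\rfloor$. Since $j^2H\le c_1^2\log n$ and $m\ge c\log n$, we have $j(N+2j)\le m/2$ if $c_1$ is small. Iterating the last display $j$ times, starting from $k=0$, we get
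\[
\Theta(\rho)\;\le\;CH2^{-j}\qquad\text{for }\rho=4^{j(N+2j)}\le\sqrt M\,.
\]
By Lemma~\ref{L-reduce},
\[
\Prob(t<T\le t+\Delta)\;\le\;C\bigl(H2^{-j}+M^{-1/4}\bigr)\;\le\;C\exp\bigl(-c(\log n)^{1/6}\bigr)\,.\qedhere
\]
\end{proof}

\begin{remark}
No property of the limit shape, and no bound on transversal fluctuations, has been used. The essential geometric input is polynomial volume growth, most visibly in Lemmas~\ref{L-ordinary} and~\ref{L-psi}(a). Some input of this kind is needed. On a regular tree with bounded weights, the recentered passage times from the root to the $n$th generation are tight \cite{DH}.
\end{remark}

\end{document}
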